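# Artin vanishing for local shtuka spaces, and the Jacquet–Langlands correspondence at supercuspidal parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an Artin vanishing theorem for diamonds. It implies that the compactly supported cohomology of every local Shimura variety, and of every moduli space of local shtukas with one leg, vanishes below the middle degree. We deduce that Hecke operators on $\mathrm{Bun}_G$ are exact at supercuspidal parameters, in characteristic zero and modulo $\ell$. For every reductive $p$-adic group, this gives a partition of the representations with supercuspidal parameter into minimal stable packets, and a Jacquet–Langlands correspondence between the packets of its extended pure inner forms.

## 1. Introduction

Mieda [M1] derived the local Jacquet–Langlands correspondence for $\mathrm{GL}_n$, with $n$ prime and invariant $1/n$, from two facts about the Drinfeld tower. A Lefschetz formula gives the character identity for virtual representations. The absence of supercuspidal cohomology outside the middle degree [M2] gives the positivity that turns this identity into a bijection. Hansen–Kaletha–Weinstein [HKW] extended the first fact to all reductive groups. We extend the second, and deduce a correspondence for all groups.

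Let $F/\mathbb Q_p$ be finite, $G/F$ connected reductive, and $\ell\ne p$. Let $b\in B(G)$, let $K\subset G(F)$ be compact open, and let $V$ be a representation of $\hat G$ on a finite free $\Lambda$-module. Write $\mathrm{Sht}_K$ for the space of local shtukas attached to $b$, of level $K$ and bounded by the weights of $V$, over a complete algebraically closed field. It carries the Satake sheaf $\mathcal S_V$, normalized to be perverse. If $V$ has minuscule highest weight $\mu$, then $\mathrm{Sht}_K$ is a local Shimura variety of dimension $d=\langle2\rho,\mu\rangle$ and $\mathcal S_V=\Lambda[d]$.

### Previous results

- Hansen and Scholze conjectured that local Shimura varieties are Stein [H1, Conj. 1.10]. By Artin vanishing for affinoids [H2, BM], this would give vanishing below the middle degree; see also [KS, Rem. 6.3.2]. Steinness is known for the Lubin–Tate and Drinfeld towers and in the $\mu$-ordinary and some Hodge–Newton reducible cases. Yang [Y] recently proved it for the basic datum $(\mathrm{GL}_n/\mathbb Q_p,(1,1,0,\dots,0))$ with $n$ odd.
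- The conjecture says nothing for non-minuscule $\mu$, where $\mathrm{Sht}_K$ is only a diamond. This includes every nontrivial case for $G_2$, $F_4$ and $E_8$.
- Hansen [H1, Thm. 1.1] proved concentration in the middle degree at supercuspidal parameters for local Shimura varieties that uniformize global ones. Global methods give finer results for many classical groups; see [DHKZ, SWu].
- For general $G$, Fu [Fu] showed that every representation with supercuspidal parameter occurs in some stable *virtual* character. Kazhdan–Varshavsky [KV] gave an endoscopic decomposition of the span of these characters.

### New results

**Theorem A.** *Let $\Lambda\in\{\mathbb F_\ell,\mathbb Z_\ell,\overline{\mathbb F}_\ell,\overline{\mathbb Q}_\ell\}$. For all $G,b,V,K$,*
$$H^i_c(\mathrm{Sht}_K,\mathcal S_V)=0\qquad(i<0).$$
*In particular, every $d$-dimensional local Shimura variety $\mathcal M$ has $H^i_c(\mathcal M,\Lambda)=0$ for $i<d$, and $H^d_c(\mathcal M,\mathbb Z_\ell)$ is torsion-free.*

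A semisimple parameter $\varphi:W_F\to{}^LG(\Lambda)$ is *supercuspidal* if it factors through no proper parabolic subgroup. For basic $b$, let $\Pi_\varphi(b)$ be the set of irreducible representations of the inner form $G_b(F)$ with Fargues–Scholze parameter $\varphi$ [FS]. We regard them as sheaves on $\mathrm{Bun}_G$, by extension by zero along $i_b:[*/G_b(F)]\to\mathrm{Bun}_G$. Let $T_V$ be the Hecke operator.

**Theorem B.** *Let $\Lambda=\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$, let $\varphi$ be supercuspidal, and let $\pi\in\Pi_\varphi(b)$. Then $T_V\pi$ is concentrated in degree $0$ for every $V$.*

This removes both the uniformization hypothesis and the minuscule hypothesis from Hansen's theorem, and proves it modulo every $\ell\neq p$.

Now let $\Lambda=\overline{\mathbb Q}_\ell\cong\mathbb C$. Write $S_\varphi$ for the centralizer of $\varphi$ in $\hat G$, $\Theta_\pi$ for the character of $\pi$, and $e(G_b)$ for the Kottwitz sign.

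**Theorem C.** *Let $\varphi$ be supercuspidal. The relation "$\pi'$ occurs in some $T_V\pi$" is an equivalence relation on $\coprod_{b\ \mathrm{basic}}\Pi_\varphi(b)$. Its classes $\Pi$, which we call packets, have the following properties.*

1. *For every basic $b$, the set $\Pi(b)=\Pi\cap\Pi_\varphi(b)$ is finite and nonempty.*
2. *There are positive integers $n_\pi$, $\pi\in\Pi$, such that the sums $S_{\Pi,b}=\sum_{\pi\in\Pi(b)}n_\pi\Theta_\pi$ satisfy*
$$e(G_b)\,S_{\Pi,b}(g)=e(G_{b'})\,S_{\Pi,b'}(g')$$
*for all stably conjugate elliptic strongly regular $g\in G_b(F)$ and $g'\in G_{b'}(F)$.*
3. *If a finite combination of characters of $G_b(F)$ with supercuspidal parameters is stable on the elliptic set, then it is a combination of the $S_{\Pi,b}$.*
4. *There are nonzero finite-dimensional representations $\delta_{\pi,\pi'}$ of $S_\varphi$ such that, for $\pi\in\Pi$ and every representation $V$ of ${}^LG$,*
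$$T_V\pi\cong\bigoplus_{\pi'\in\Pi}\pi'\boxtimes\mathrm{Hom}_{S_\varphi}(\delta_{\pi,\pi'},V\circ\varphi)$$
*compatibly with $W_F$. The sheaf $\bigoplus_{\pi\in\Pi}\pi^{\oplus n_\pi}$ is a perverse Hecke eigensheaf.*

Thus the sets $\Pi(b)$ are the minimal sets supporting a stable character on the elliptic locus. The bijection $\Pi(b)\mapsto\Pi(b')$ is determined by the character identity (2). This is the Jacquet–Langlands correspondence. If $G$ has connected centre, the $G_b$ exhaust its inner forms. If $G$ is tame and $p$ does not divide the order of its Weyl group, the representations concerned are exactly the non-singular supercuspidals [CF]. Our theorems need no such restriction.

We do not prove Steinness itself. Theorem C does not cover discrete series with non-supercuspidal parameter. It also does not assert that a Fargues–Scholze fibre is a single packet, or identify $\Pi$ with $\mathrm{Irr}(S_\varphi)$.

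The main new ingredient is Theorem 2.1. Embedding infinite-level spaces in Banach–Colmez spaces goes back to Scholze–Weinstein [SW1]. That Artin vanishing should give concentration in the middle degree was pointed out in [H1, §1.3]. Applying [HKW] to an averaged eigensheaf is the idea of [Fu], credited there to Scholze.

## 2. Artin vanishing for diamonds

### 2.1. Conventions and statement

Let $C$ be a complete algebraically closed field of characteristic $p$ with $|C^\times|=\mathbb R_{>0}$. Coefficients are $\mathbb F_\ell$, and complexes are bounded below. Rigid spaces are adic spaces. We identify them with their diamonds, which does not change étale sites [S, 15.6].

We write $\mathbb B^n$ for the closed unit polydisc, $\mathcal H(x)$ for the completed residue field of a point, $\tilde L$ for the residue field of a valued field $L$, and $\mathrm{Spa}\,L$ for $\mathrm{Spa}(L,\mathcal O_L)$.

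A point $x$ of a diamond over $C$ comes from a quasi-pro-étale geometric point $\mathrm{Spa}(C_x,C_x^+)$. Put
$$\delta(x)=\operatorname{trdeg}(\tilde C_x/\tilde C).$$
This is unchanged by étale maps, profinite torsors and closed immersions.

A complex is *overconvergent* if all specialization maps between its stalks are isomorphisms. We use four standard facts.

**(F1)** Cohomology commutes with cofiltered limits of spatial diamonds [S, 14.9].

**(F2)** Pullback along a torsor under a pro-$p$ group is injective on cohomology, by (F1) and the trace map. A complete field $M\supset C$ with separably closed residue field has pro-$p$ Galois group. So base change from such an $M$ to $\widehat{\overline M}$ is injective on cohomology.

**(F3)** Let $j:V\to W$ be a quasicompact open immersion. The closure $\overline V$ consists of the points whose rank-one generalization lies in $V$. If $A$ is overconvergent, then $Rj_*j^*A$ is the extension by zero of $A|_{\overline V}$, as one checks on stalks. In particular, $V$ and $W$ have the same cohomology if they have the same rank-one points. With (F1), this shows that direct image along a quasicompact quasiseparated map preserves overconvergence.

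**(F4)** Let $L\supset C$ be complete and algebraically closed. An affine étale scheme $V$ over $\mathbb A^n_{\tilde L}$ has a unique formal étale lift, whose generic fibre $V_\eta$ is an affinoid étale over $\mathbb B^n_L$. This defines the specialization map $\lambda$ of étale sites.

- (a) The limit of the $V_\eta$ over the neighbourhoods of a geometric generic point is $\mathrm{Spa}\,M$. Here $M$ is the completed maximal unramified extension of the field of the Gauss point.
- (b) If $y$ is a closed point and $\mathcal G$ vanishes on the closed set $\lambda^{-1}(y)$, then $(R\lambda_*\mathcal G)_y=0$. This is proper base change for admissible blow-ups; see [Hu, 3.5.8, 3.5.11] and [GW, §6].

Let $X$ be a separated spatial diamond over $C$. Call a complex on $X$ *geometric* if it lies in the thick subcategory generated by the $Rf_*\mathbb F_\ell$, where $f:D\to X$ is proper and $D$ is a spatial diamond cohomologically smooth over $C$. Geometric complexes are overconvergent. They remain geometric after extension of $C$ and after quasicompact separated étale pullback.

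**Theorem 2.1.** *Suppose there are a torsor $q:\tilde X\to X$ under a pro-$p$ group $H$ and a closed immersion $\iota:\tilde X\to\mathbb B^N$. Let $A$ be a geometric complex such that*
$$A_x\in D^{\le-\delta(x)}\quad\text{for all }x\in X.\tag{$*$}$$
*Then $H^i(X,A)=0$ for $i>0$.*

The space $\tilde X$ need not be of finite type, so Noether normalization is not available. Instead we shrink the space carrying a hypothetical nonzero class until it is a single point.

Put $Y=\mathbb B^N$ and $\mathcal F=\iota_*q^*A$. This complex is overconvergent and satisfies $(*)$. By (F2), it suffices to show that $H^i(Y,\mathcal F)=0$ for $i>0$. We also write $\mathcal F$ for its pullbacks.

### 2.2. Open and closed tubes

**Lemma 2.2.** *Let $A$ be geometric on a separated spatial diamond $W$ over a complete algebraically closed field $C'\supset C$. Then the groups $H^i(W,A)$ are finite. If $j:V\to W$ is a quasicompact open immersion and $t:W\setminus\overline V\to W$ is the inclusion, then*
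$$j_!j^*A\to A\to Rt_*t^*A$$
*is an exact triangle.*

*Proof.* Both assertions pass to cones and summands. They also pass to proper direct images: these commute with $j_!$, and $f^{-1}(\overline V)=\overline{f^{-1}(V)}$ by (F3). So we may assume that $W$ is cohomologically smooth and $A=\mathbb F_\ell$.

By [S, Thm. 25.1], constructible complexes on $W$ have finite cohomology and are reflexive for $R\mathcal Hom(-,\mathbb F_\ell)$. The dual of $j_!\mathbb F_\ell$ is $Rj_*\mathbb F_\ell$. By (F3), this is the cone of $t_!\mathbb F_\ell\to\mathbb F_\ell$. Dualizing again gives the triangle. ∎

**Lemma 2.3.** *Let $C'\supset C$ be complete and algebraically closed, and let $U$ be an affinoid étale over $Y_{C'}$. For $g=(g_1,\dots,g_n):U\to\mathbb B^n$, put*
$$U(r)=\{|g_k|\le r\text{ for all }k\},\qquad j:\textstyle\bigcup_k\{|g_k|=1\}\hookrightarrow U.$$
*If $\alpha\in H^i(U,\mathcal F)$ vanishes on $U(r)$ for every $r<1$, then $\alpha$ lifts to $H^i(U,j_!j^*\mathcal F)$.*

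*Proof.* Let $\tilde W=U\times_Y\tilde X$. For a small open subgroup $H'\subset H$, it descends to a quasicompact separated étale $W\to\tilde X_{C'}/H'$ [S, 11.23]. After shrinking $H'$, the class $\alpha$ descends to $\alpha_0\in H^i(W,A)$.

By quasicompactness we may shrink $H'$ further so that $|g_k(hx)-g_k(x)|\le1/2$ on $H'\times\tilde W$. Then $\bigcup_k\{|g_k|=1\}$ descends to a quasicompact open $V\subset W$. For $r\ge1/2$, the sets $U(r)\times_Y\tilde X$ descend to quasicompact opens $W(r)$. By (F3),
$$\bigcup_{r<1}W(r)=W\setminus\overline V.$$

By (F2), $\alpha_0$ vanishes on each $W(r)$. Their cohomology groups are finite, so there is no $\varprojlim^1$ term, and $\alpha_0$ vanishes on $W\setminus\overline V$. Apply Lemma 2.2 and pull back to $\tilde W$. ∎

### 2.3. Slices

Let $L_e$ be the completed algebraic closure of the field of the Gauss point of $\mathbb B^e$. An *$e$-slice* is an affinoid $L_e$-space
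$$Z=U\times_S\mathrm{Spa}\,L_e.$$
Here $S$ is an affinoid étale neighbourhood of $\mathrm{Spa}\,L_e\to\mathbb B^e$, the affinoid $U$ is étale over $Y$, and $U\to S$ is any $C$-morphism.

We may *shrink $S$*, that is, replace it by a finer neighbourhood and $U$ by its pullback. Then $Z$ is the limit of the resulting spaces $U$. The ring $R=\varinjlim\mathcal O(U)$ has dense image in $\mathcal O(Z)$. The image $L_e'$ of $\varinjlim\mathcal O(S)$ is dense in $L_e$.

Three operations produce new slices.

1. A Weierstrass domain $\{|h_k|\le r_k\}\subset Z$, with finitely many $h_k\in R$ and $r_k>0$, is an $e$-slice.
2. Let $g:U\to\mathbb B^n$, and let $V$ be affine étale over $\mathbb A^n_{\tilde L_e}$. Then $Z_V=Z\times_{\mathbb B^n}V_\eta$ is an $e$-slice. Indeed, $V$ descends to $\mathbb A^n\times S_0$ for some affine $S_0$ étale over $\mathbb A^e_{\tilde C}$. Lift it formally, and shrink $S$ so that it maps to $S_{0,\eta}$.
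3. For $h\in R^m$, the geometric fibre of $h:Z\to\mathbb A^m$ over the Gauss point is an $(e+m)$-slice. To see this, use $\{|h_k|\le1\}\subset U$ and its map to $S\times\mathbb B^m$.

We prove by descending induction on $e$:

> $P(e)$: For every $e$-slice $Z$ and every $i>-e$, we have $H^i(Z,\mathcal F)=0$.

Every point of an $e$-slice maps to a point of $Y$ with $\delta\ge e$. So slices are empty for $e>N$. Since $Y$ is a $0$-slice, $P(0)$ gives the theorem.

Assume $P(e')$ for all $e'>e$. Write $L=L_e$ and $L'=L'_e$. Suppose that $Z$ is an $e$-slice and that $0\ne\alpha\in H^i(Z,\mathcal F)$ with $i>-e$. Steps 1 and 2 apply to every such pair $(Z,\alpha)$.

**Step 1.** *If $h\in R$ and $|h|\le1$ on $Z$, then $\alpha$ is nonzero on $\{|h-a|\le r\}$ for some $a\in L'$ and $0<r<1$.*

We may assume that $\alpha$ and $h$ are defined on $U$ and that $|h|\le1$ on $U$. Choose a closed immersion $g:U\to\mathbb B^n$ with $g_1=h$. It induces a closed immersion $g:Z\to\mathbb B^n_L$. Put $\Psi=R\lambda_*g_*\mathcal F$, a complex on $\mathbb A^n_{\tilde L}$.

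Let $y$ be a point whose closure has dimension $m\ge1$. We claim that
$$\Psi_{\bar y}\in D^{\le-e-m}.\tag{1}$$
This stalk is the cohomology of $Z_{(y)}=\varprojlim Z_V$, where $V$ runs over the neighbourhoods of $\bar y$. Choose $m$ coordinates that form a transcendence basis at $y$. By (F4a), the resulting map $Z_{(y)}\to\mathbb B^m_L$ factors through $\mathrm{Spa}\,M$, where $\tilde M$ is separably closed.

By (F2), the cohomology of $Z_{(y)}$ injects into that of $Z_{(y)}\times_M\widehat{\overline M}$. The map from this space to $Z_V$ factors through the geometric fibre of $Z_V$ over the Gauss point of $\mathbb B^m_L$. That fibre is an $(e+m)$-slice, so $P(e+m)$ gives (1).

Artin vanishing for affine schemes holds for arbitrary torsion sheaves [SGA4, XIV, §3]. With (1), it gives
$$H^u(\mathbb A^n_{\tilde L},\mathcal H^v\Psi)=0\qquad\text{for }u>\max(0,-e-v).$$
Since $i>-e$, the group $H^i(Z,\mathcal F)$ therefore injects into $H^0(\mathbb A^n_{\tilde L},\mathcal H^i\Psi)$. By (1), $\alpha$ has a nonzero germ at a *closed* point. After shrinking $S$ and translating $g$ by functions on $S$, we may assume that this point is the origin.

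It remains to show that $\alpha$ is nonzero on some $Z(r)$ with $r<1$, in the notation of Lemma 2.3. Suppose not. To apply that lemma we thicken the slice.

Let $B\subset\mathbb B^e_L$ be a closed polydisc of small radius $\varepsilon<1$ around the tautological $L$-point. Since $S$ is étale over $\mathbb B^e$, the polydisc $B$ lifts to an open subspace of $S_L$ through the given point.

The reduction of $B\to\mathbb B^e_C$ is constant, with value the geometric generic point. By Hensel's lemma and (F4a), this map factors through $\mathrm{Spa}\,M_0$, where $M_0\subset L$ is the completed maximal unramified extension of the field of the Gauss point. Now $S\times_{\mathbb B^e}\mathrm{Spa}\,M_0$ is finite étale over $M_0$, and $B$ is connected. Hence $B\to S$ factors through $\mathrm{Spa}\,M_1$ for a finite extension $M_1\subset L$ of $M_0$.

By (F2), $\alpha$ vanishes on $U(r)\times_S\mathrm{Spa}\,M_1$, and hence on $U(r)\times_SB$, for all $r<1$. The affinoid $U\times_SB$ is étale over $Y_L$, so Lemma 2.3 applies to it. Restricting to the centre of $B$, we find that $\alpha$ lifts to $H^i(Z,j_!j^*\mathcal F)$. By (F4b), its germ at the origin is zero. This is a contradiction.

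**Step 2.** *For every $h\in R$, the section of $R^ih_*\mathcal F$ on the analytic line $\mathbb A^1_L$ defined by $\alpha$ is nonzero.*

Consider the closed discs $D$ of positive radius such that $\alpha$ is nonzero on $h^{-1}(D)$. Every disc has a centre in $L'$, so these preimages are slices. Choose a maximal chain of such discs. By Step 1, after rescaling, it has no smallest member.

Let $I$ be the intersection of the chain. By (F1), $\alpha$ is nonzero on $h^{-1}(I)$. Suppose that $I$ has an $L$-point and that the radii have positive infimum. Then $I$ contains a closed disc with the same rank-one points as $I$. By (F3), that disc would be a smallest member of the chain, which is impossible.

So $I$ is a single point $y$ of type 1 or 4, and $\mathcal H(y)$ has residue field $\tilde L$. By (F2), $\alpha$ is nonzero on the geometric fibre over $y$.

**Step 3.** *The contradiction.*

Consider families of Weierstrass domains in $Z$, defined by elements of $R$, that are closed under finite intersections and on whose members $\alpha$ is nonzero. By Zorn's lemma there is a maximal such family $\Phi$. By (F1), $\alpha$ is nonzero on $E=\bigcap_{W\in\Phi}W$. For $h\in R$, put
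$$\|h\|=\inf_{W\in\Phi}\ \sup_W|h|.$$

Suppose that $\|h\|=1$. For $W\in\Phi$, let $\Sigma(W)\subset\mathbb A^1_L$ be the support of the section that Step 2 attaches to $(W,\alpha|_W,h)$. These sets are nonempty, closed and uniformly bounded, and they decrease with $W$. So they have a common point $y$. By overconvergence, we may take $y$ of rank one.

The point $y$ lies in the unit disc because $\|h\|=1$. It is not the Gauss point, by $P(e+1)$. Hence it lies in a disc with centre $a\in L'$ and radius $r<1$. This disc is open in the adic line, so $\alpha$ is nonzero on $W\cap\{|h-a|\le r\}$ for all $W\in\Phi$. By maximality, $\{|h-a|\le r\}$ belongs to $\Phi$. It follows that $|a|=1$.

After rescaling, we conclude that every $h\in R$ either vanishes on $E$, or satisfies $|h-a|\le r|a|$ on $E$ for some $a\in L^\times$ and $r<1$. Thus all points of $E$ induce the same valuation on the dense ring $R$. So $E$ is a single point $x$, and $\mathcal H(x)$ has residue field $\tilde L$.

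By (F2), $H^i(E,\mathcal F)$ injects into $\mathcal H^i(\mathcal F)_{\bar x}$. The image of $x$ in $Y$ has $\delta\ge e$, so this stalk vanishes by $(*)$. This contradiction proves $P(e)$, and hence Theorem 2.1. ∎

## 3. Proof of Theorem A

Cohomology does not depend on the algebraically closed base field. We choose that field to have tilt $C$ as in §2. It defines a point $\infty$ on the Fargues–Fontaine curve of $C$.

The space $\mathrm{Sht}_\infty$ parametrizes modifications $\mathcal E_1\dashrightarrow\mathcal E_b$ at $\infty$ with the given bound. It is a $G(F)$-torsor over an open subspace of a finite union of Schubert varieties in the $B^+_{\mathrm{dR}}$-Grassmannian. The quotient $\mathrm{Sht}_K=\mathrm{Sht}_\infty/K$ is separated and étale over that union [SW2, Lecture 23].

**Proposition 3.1.** *If $K$ is pro-$p$, then $\mathrm{Sht}_K$ is an increasing union of quasicompact opens $U_r$, each admitting a torsor under a pro-$p$ group that embeds as a closed subspace of a closed polydisc.*

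*Proof.* Choose a closed embedding $G\subset\mathrm{SL}_n$ with $K\subset\mathrm{SL}_n(\mathcal O_F)$. The complement of $\infty$ in the algebraic curve is the spectrum of a principal ideal domain $B_e$. Trivialize over $B_e$ the vector bundle attached to $\mathcal E_b$. The $G$-torsor $\mathcal E_b$ then becomes a closed subscheme of the matrix space $M_{n,B_e}$, with $G$ acting by right multiplication.

Let $\mathcal B_m$ be the Banach–Colmez space of sections of $\mathcal O(m\infty)\cong\mathcal O(m)$. The matrix of a bounded modification has poles of bounded order. So for large $m$ we get a $G(F)$-equivariant injection
$$\mathrm{Sht}_\infty\hookrightarrow M_n(\mathcal B_m).$$
This is a closed immersion. Indeed, the finitely many equations of $\mathcal E_b$ define maps to spaces $\mathcal B_{m'}$, which are separated [FS, §II.2]. On their common zero locus, the bound on the modification is a closed condition [SW2, §19.2].

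Two linearly independent sections of $\mathcal O(1)$ have no common zero. Their monomials of degree $m-1$ therefore give an exact sequence
$$0\to\mathcal O^{m-1}\to\mathcal O(1)^m\to\mathcal O(m)\to0.$$
By [FS, II.2.5], the map $E:=M_n(\mathcal B_1^m)\to M_n(\mathcal B_m)$ is a torsor under $\Gamma=M_n(F^{m-1})$. It is equivariant for $G(F)$.

The space $\mathcal B_1$ is the perfectoid open unit disc, with its $\mathcal O_F$-module structure given by a Lubin–Tate law [FS, II.2.2]. Hence the closed polydisc $E_r\subset E$ of radius $r<1$ is a $K$-stable open subgroup. The group $\Gamma_r=\Gamma\cap E_r$ is open in $\Gamma$ and closed in $E_r$. It is therefore compact, and so pro-$p$. The quotients $E_r/\Gamma_r$ are open in $M_n(\mathcal B_m)$ and exhaust it.

Let $\tilde U_r$ be the preimage of $\mathrm{Sht}_\infty$ in $E_r$. It is closed in $E_r$. It is a torsor under the pro-$p$ group $K\ltimes\Gamma_r$ over a quasicompact open $U_r\subset\mathrm{Sht}_K$, and these opens exhaust $\mathrm{Sht}_K$. ∎

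**Lemma 3.2.** *Every Satake sheaf over $\mathbb F_\ell$ is geometric and satisfies $(*)$.*

*Proof.* On the Schubert cell $\mathrm{Gr}_\nu$, its cohomology sheaves are constant of finite rank and lie in degrees $\le-\langle2\rho,\nu\rangle$.

The cell is a finite union of Iwahori orbits. Each orbit is the isomorphic image of the open cell of a Demazure variety $D$, which is an iterated $\mathbb P^1$-bundle of length at most $\langle2\rho,\nu\rangle$ [FS, §VI.5]. The boundary of the open cell is a union of smaller Demazure varieties, and their intersections are again Demazure varieties. So the extension by zero of the constant sheaf on each orbit is geometric. This gives the first assertion.

Each $\mathbb P^1$-bundle raises $\delta$ by at most one, since tilting preserves residue fields. Thus $\delta\le\langle2\rho,\nu\rangle$ on $\mathrm{Gr}_\nu$, which gives $(*)$. ∎

*Proof of Theorem A.* The Hochschild–Serre spectral sequence for a finite Galois cover reduces us to the case where $K$ is pro-$p$. The Satake category is stable under Verdier duality $\mathbb D$. So for $\Lambda=\mathbb F_\ell$, Theorem 2.1 gives
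$$H^i_c(U_r,\mathcal S_V)^*=H^{-i}(U_r,\mathbb D\mathcal S_V)=0\qquad(i<0).$$
Dévissage and a derived inverse limit give the same vanishing on $U_r$ over $\mathbb Z_\ell$. Now take the colimit over $r$.

Irreducible representations of $\hat G$ over $\overline{\mathbb F}_\ell$ and $\overline{\mathbb Q}_\ell$ come from $\mathbb F_\ell$ and $\mathbb Z_\ell$ by flat base change. This gives the other two cases. Finally, the vanishing of $H^{-1}_c$ modulo $\ell$ shows that $H^0_c$ over $\mathbb Z_\ell$ is torsion-free. ∎

## 4. Proof of Theorem B

We use the following facts from [FS, Ch. IX]. The functors $T_V$ preserve colimits, compact objects, and objects with admissible stalks. They satisfy $T_{V\otimes V'}=T_VT_{V'}$, so $T_{V^*}$ is adjoint to $T_V$ on both sides. They commute with excursion operators.

For basic $b$ there is a Hecke-equivariant isomorphism $\mathrm{Bun}_G\cong\mathrm{Bun}_{G_b}$. So statements proved for $b=1$ hold for all basic $b$. Degrees refer to the usual degrees of stalks.

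Let $G^1\subset G(F)$ be the common kernel of the characters $|\chi|$, for $\chi:G\to\mathbb G_m$ defined over $F$.

**Lemma 4.1.** *If a smooth representation $\sigma$ of $G(F)$ is projective over $G^1$, then $T_V(i_{1!}\sigma)\in D^{\ge0}$.*

*Proof.* By [FS, §IX.3], the stalk at any $b\in B(G)$ is
$$R\Gamma_c(\mathrm{Sht}_\infty,\mathcal S)\otimes^L_{G(F)}\sigma\tag{2}$$
for a Satake sheaf $\mathcal S$. The first factor is the colimit over $K$ of the cohomology at level $K$, so it lies in $D^{\ge0}$ by Theorem A.

For each $\chi$, the modifications $\mathcal O\dashrightarrow\chi_*\mathcal E_b$ at $\infty$ form an $F^\times$-torsor. Taking valuations gives an equivariant locally constant map from $\mathrm{Sht}_\infty$ to a set on which $G(F)/G^1$ acts freely. Hence the first factor of (2) is compactly induced from a $G^1$-stable direct summand $Q$. So (2) equals $Q\otimes^L_{G^1}\sigma$, which lies in $D^{\ge0}$. ∎

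Let $\mathfrak m$ be the maximal ideal of the excursion algebra attached to $\varphi$, and let $\pi\in\Pi_\varphi(1)$. Then $\mathfrak m$ kills $i_{1!}\pi$, $i_{1*}\pi$ and their Hecke transforms.

Parameters of representations on non-basic strata factor through proper Levi subgroups. So do the parameters of subquotients of properly induced representations [FS, IX.7.2, IX.7.3]. As in [FS, §X.2], it follows that:

- $\pi$ is cuspidal, and $i_{1!}\pi=i_{1*}\pi$;
- $T_V\pi$ is supported on the basic strata;
- its stalk cohomology at $b$ is admissible, with all irreducible subquotients in $\Pi_\varphi(b)$.

**Lemma 4.2.** *The representation $\pi$ embeds in a finite-length representation $I$ that is projective over $G^1$ and has all its constituents in $\Pi_\varphi(1)$.*

*Proof.* In characteristic zero, take $I=\pi$.

In characteristic $\ell$, choose a discrete torsion-free cocompact subgroup $Z_0$ of the centre. It acts on $\pi$ by a character $\omega$. Matrix coefficients of cuspidal representations are compactly supported modulo the centre [V, II.2]. So for a small pro-$p$ group $K$, the representation $\pi$ embeds in
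$$P=\text{c-Ind}_{KZ_0}^{G(F)}\omega,$$
where $\omega$ is extended trivially to $K$. This representation is finitely generated, and it is projective over $G^1$.

The non-supercuspidal parameters form a closed subset, because flag varieties are proper. By compatibility with parabolic induction [FS, IX.7.3] and Frobenius reciprocity, some excursion operator $f\notin\mathfrak m$ therefore kills all proper Jacquet modules of $P$.

Then $fP$ is cuspidal and finitely generated, and $Z_0$ acts on it by $\omega$. So it has finite length. For large $n$ we get $P=\ker f^n\oplus f^nP$. Take for $I$ the summand of $f^nP$ on which $\mathfrak m$ is nilpotent. ∎

*Proof of Theorem B.* We first show that $T_V\pi\in D^{\ge0}$. In characteristic zero this is Lemma 4.1.

In characteristic $\ell$, the definition of $T_V$ by pullback, tensor product with $\mathcal S_V$ and proper direct image bounds its amplitude below. Let $c$ be the least degree in which $T_V\pi$ is nonzero for some $\pi\in\Pi_\varphi(1)$, and choose such a $\pi$. With $I$ as in Lemma 4.2, we have $\mathcal H^{c-1}T_V(I/\pi)=0$. Hence $\mathcal H^cT_V\pi$ injects into $\mathcal H^cT_VI$, and Lemma 4.1 gives $c\ge0$.

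An admissible representation is the union of its finite-length subrepresentations [V, II.5]. So $T_V\tau\in D^{\ge0}$ for every $V$ and every admissible $\tau$ whose irreducible subquotients lie in some $\Pi_\varphi(b)$.

Suppose that the top nonzero degree $k$ of $T_V\pi$ is positive. Then there is a nonzero map $T_V\pi\to\tau[-k]$ with $\tau$ as above. By adjunction, there is a nonzero map $\pi\to T_{V^*}\tau[-k]$. Its target lies in $D^{\ge k}$, which is a contradiction. ∎

## 5. Proof of Theorem C

Let $\mathcal A$ be the category of finite direct sums of members of $\coprod_b\Pi_\varphi(b)$.

For such a member $\pi$, the object $T_V\pi$ is compact and has admissible stalks. By Theorem B it is therefore a finite sum of representations of finite length. The centre of $G(F)$ acts on $\mathrm{Sht}_\infty$ in the same way through $G(F)$ and through $G_b(F)$. So these representations have the central character of $\pi$. Their constituents are supercuspidal, so they are semisimple. Thus $T_V$ preserves $\mathcal A$.

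### The action of the centralizer

The spectral action [FS, Ch. X] gives maps
$$\big(\mathcal O(Z^1(W_F,\hat G))\otimes\mathrm{Hom}(V,V')\big)^{\hat G}\to\mathrm{Hom}(T_V,T_{V'}),$$
compatible with composition and tensor products. On $\mathcal A$, the ideal $\mathfrak m$ acts as zero.

The component of $\varphi$ in $Z^1(W_F,\hat G)$ is smooth and consists of the conjugates of unramified twists of $\varphi$ [FS, §X.2]. By homogeneity, $\mathfrak m$ cuts out the reduced orbit $\hat G/S_\varphi$. So on $\mathcal A$ the maps above factor through $\mathrm{Hom}_{S_\varphi}(V,V')$.

Every representation of $S_\varphi$ is a summand of the restriction of some $V$. We obtain a monoidal action $W\mapsto\mathrm{Act}_W$ of $\mathrm{Rep}(S_\varphi)$ on $\mathcal A$, with
$$T_V=\bigoplus_{W\in\mathrm{Irr}(S_\varphi)}\mathrm{Act}_W\otimes\mathrm{Hom}_{S_\varphi}(W,V).\tag{3}$$
For $V\in\mathrm{Rep}({}^LG)$, the Weil group acts on the second factor through $\varphi$.

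### Parts (1) and (4)

The relation in the theorem is reflexive. It is transitive by monoidality and symmetric by adjunction.

The basic classes are indexed by $\pi_1(G)_{\mathrm{Gal}}=X^*(Z(\hat G)^{\mathrm{Gal}})$. For irreducible $W$, the functor $\mathrm{Act}_W$ translates this index by the central character of $W$, up to a fixed sign convention. Since $S_\varphi/Z(\hat G)^{\mathrm{Gal}}$ is finite, each central character occurs for a finite nonempty set of irreducible $W$. Also $\mathrm{Act}_W\pi\ne0$, because $W^*\otimes W$ contains the trivial representation. This proves (1).

Put
$$\delta_{\pi,\pi'}=\bigoplus_WW^{\oplus[\mathrm{Act}_W\pi:\pi']}.$$
Then (3) gives the formula in (4). Fix $\pi_0\in\Pi$, put $n_\pi=\dim\delta_{\pi_0,\pi}>0$, and let
$$\mathcal F_\Pi=\mathrm{Act}_{\mathcal O(S_\varphi)}\pi_0=\bigoplus_{\pi\in\Pi}\pi^{\oplus n_\pi}.$$
The tensor identity for the regular representation makes $\mathcal F_\Pi$ a Hecke eigensheaf. In particular,
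$$T_V\mathcal F_\Pi\cong\mathcal F_\Pi^{\oplus\dim V}.\tag{4}$$
The sheaf $\mathcal F_\Pi$ lies in degree zero on the basic strata, which have dimension zero, and it is cleanly extended from them. So it is perverse.

### Part (2)

We may assume that $b=1$. Let $g\in G(F)$ be elliptic and strongly regular, with centralizer $T$.

Each $\beta\in B(T)=X_*(T)_{\mathrm{Gal}}$ determines a basic class $b(\beta)$ and a conjugacy class $g_\beta$ in $G_{b(\beta)}(F)$. All stable conjugates of $g$ in the groups $G_{b'}(F)$, for $b'$ basic, arise in this way [HKW, §3.2].

Let $A$ be a sum of objects of $\mathcal A$ that is finite on each stratum. Put
$$f_A(\beta)=e(G_{b(\beta)})\,\Theta_{i_{b(\beta)}^*A}(g_\beta).$$
Since $i_{b!}=i_{b*}$ on our representations, the Lefschetz formula [HKW, Thm. 6.5.2] reads
$$f_{T_VA}(\beta)=\sum_{\nu\in X_*(T)}\dim V[\nu]\;f_A(\beta+\nu).\tag{5}$$
That theorem does not assume the local Langlands conjecture. Its sign $(-1)^{\langle2\rho,\nu\rangle}$ is the ratio of the two Kottwitz signs. A change of conventions replaces $V$ by $V^*$, which does not affect the argument.

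By (4) and (5), the function $f=f_{\mathcal F_\Pi}$ equals its own average over translates by the weights of any $V$. Take $V=\mathrm{Lie}\,\hat G$. Since $T$ is elliptic, the coroots generate a finite subgroup $B_0\subset B(T)$. The maximum principle, applied to the real and imaginary parts of $f$, shows that $f$ is constant on the cosets of $B_0$.

Now let $V$ be irreducible with an arbitrary extremal weight $\nu$. All its weights lie in $\nu+B_0$, so $f(\beta+\nu)=f(\beta)$. Hence $f$ is constant, which is (2).

### Part (3)

Suppose that $\sum c_\pi\Theta_\pi$ is stable on the elliptic set of $G_b(F)$. Let $V$ be trivial on $Z(\hat G)^{\mathrm{Gal}}$, so that $T_V$ preserves the component of $b$.

By (5), $T_V$ multiplies this combination by $\dim V$ on the elliptic set. Supercuspidal characters are linearly independent there, by the orthogonality relations. So for each packet $\Pi$, the vector $c=(c_\pi)_{\pi\in\Pi(b)}$ satisfies
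$$M_Vc=(\dim V)\,c,\qquad\text{where }(M_V)_{\pi',\pi}=[T_V\pi:\pi'].$$

By Theorem B, the entries of $M_V$ are actual multiplicities. Since $\Pi(b)$ is finite, we can take $V$ to be a direct sum for which all entries are strictly positive. By (4), the positive vector $(n_\pi)$ is an eigenvector with the same eigenvalue $\dim V$. By the Perron–Frobenius theorem, this eigenspace is one-dimensional. Hence $c$ is a multiple of $(n_\pi)$, which proves (3). ∎
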